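\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rank}{\operatorname{rank}}

\title{Learning arithmetic formulas of any depth with wide product gates\\ in the non-degenerate case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that recovers a random arithmetic formula, of any depth and any additive fan-in, from black-box access to its output. Consider a formula with alternating layers of sum gates of fan-in $s$ and product gates of fan-in $w$, whose leaves are linear forms in $n$ variables. Suppose that its size is at most $n^a$, its degree is at most $n^{1/300}$, and $w$ exceeds a constant depending only on $a$. Unless the leaf coefficients lie on a hypersurface of polynomial degree, the algorithm outputs the formula itself, up to reordering and scaling. The exponent of the running time is an absolute constant. The theorem extends to irregular trees and to multilinear and set-multilinear formulas.

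At depth four, we learn non-degenerate sums of $s\le n^{\Omega(d/t)}$ products of degree-$t$ polynomials, of total degree $d$, in time $\poly(n^t,s)$, provided $d/t$ exceeds a constant and $n\ge d^{400t}$. This matches the known lower bound for the model up to the constant in the exponent.

We use the lower bound measure with which Garg, Kayal and Saha learned sums of powers, but we never determine its value on the terms of the formula. The required direct sums come instead from symmetry and from a bound on orders of vanishing. Both arguments are insensitive to the internal structure of the factors, which allows recursion to any depth.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{reconstruction} problem asks for a small arithmetic circuit computing a polynomial that is given as a black box. The learning is \emph{proper} if the output belongs to the same class as the hidden circuit. In the worst case, finding a smallest representation is NP-hard already for tensors \cite{Has90}. Moreover, efficient learning of a class implies lower bounds against it \cite{FK09}. A natural goal is therefore to learn \emph{almost all} circuits in the classes for which lower bounds are known.

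Kayal and Saha \cite{KS19} achieved this for homogeneous depth three circuits. Garg, Kayal and Saha \cite{GKS20} developed the idea into a general scheme and applied it to sums of powers of low-degree polynomials. Their lower bound holds for sums of \emph{products} of low-degree polynomials, and they expected that learning would extend to this model too. They also asked for algorithms for deeper classes, naming set-multilinear circuits, multilinear formulas and regular formulas.

We answer the first question. We answer the second, at every depth, for formulas of degree $n^{\Omega(1)}$ or less whose product gates are wide in the sense defined next.

\subsection{The model and our results}

A formula in $x_1,\ldots,x_N$ is a tree whose root is a sum gate. The children of a sum gate are product gates, and the children of a product gate are sum gates or leaves. A leaf $u$ comes with a degree $t_u\ge1$ and sets of variables $X_{u,1},\ldots,X_{u,t_u}$, which may overlap or coincide. It is labelled by a linear combination of the monomials that take one variable from each set. For example, a leaf can be a linear form in some of the variables, a dense form, or a set-multilinear form. The \emph{shape} of the formula is all this data except the coefficients of the leaves.

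\begin{definition}
A shape has \emph{parameters} $(n,d,s,w,\tau)$, where $s,w\ge2$, if the following hold.
\begin{enumerate}
\item It is homogeneous of degree $d$; in particular, the children of a sum gate have equal degrees.
\item Every sum gate has between $2$ and $s$ children.
\item Every child of a product gate of degree $D$ has degree at most $D/w$.
\item Leaves have degree at most $\tau$, sum gates have degree greater than $\tau$, and $|X_{u,i}|\ge n$ for all $u,i$.
\end{enumerate}
We put $\sigma:=s^{\log d/\log w}$.
\end{definition}

A path contains at most $\log d/\log w$ sum gates. Hence the formula has at most $d\sigma$ leaves and at most $2d\sigma$ nodes. To \emph{recover} a formula means to output a formula for the same polynomial that differs from it only by reordering children and multiplying leaves by nonzero constants.

Throughout, $\F$ has characteristic zero, or is finite of characteristic greater than $d$. Running time counts field operations, queries and factorizations of univariate polynomials. Over finite fields, each factorization takes randomized polynomial time.

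\begin{theorem}[Learning non-degenerate formulas]\label{thm:main}
There are an absolute constant $C$ and a randomized algorithm with the following property. Fix a shape with parameters $(n,d,s,w,\tau)$ such that
\[
n\ge d^{300},\qquad w\ge C\,(1+\log_n\sigma)^8,\qquad |\F|\ge(n\sigma)^C .
\]
There is a nonzero polynomial $P$ in the leaf coefficients, of degree at most $(n\sigma)^C$, such that every formula of this shape with $P\neq0$ is recovered with probability at least $0.9$. The algorithm receives only the parameters and black-box access to the output polynomial. It runs in time $\poly(N^\tau,\sigma)$.
\end{theorem}

If the coefficients are drawn independently and uniformly from a finite set $\Omega\subseteq\F$, then $P\ne0$ with probability at least $1-(n\sigma)^C/|\Omega|$, by the Schwartz--Zippel lemma. Now suppose that all sum gates have fan-in $s$, all product gates have fan-in $w$, and there are $\Delta$ layers of each above linear leaves. Then $d=w^\Delta$, and $\sigma=s^\Delta$ is less than the size. This gives the following.

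\begin{corollary}[Learning random formulas of any depth]
For every $a$ there is a $w_0$ such that the following holds for all $s\ge2$, $\Delta\ge1$ and $w\ge w_0$. Let a formula as just described have size at most $n^a$ and degree at most $n^{1/300}$. Let its leaves be linear forms in $n$ variables with random coefficients from a set of sufficiently large polynomial size. With high probability it can be recovered in time polynomial in $n$ and its size. The exponent does not depend on $a$, $s$, $w$ or $\Delta$.
\end{corollary}

At depth four we reach a much larger top fan-in.

\begin{theorem}[Learning sums of products of low-degree polynomials]\label{thm:four}
There are an absolute constant $C$ and a randomized algorithm with the following property. Let $d\ge400t$, $n\ge d^{400t}$, $2\le s\le n^{d/(800t)}$ and $|\F|\ge(ns)^C$. Consider homogeneous $\Sigma\Pi\Sigma\Pi^{[t]}$ formulas of degree $d$,
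\[
f=\sum_{i=1}^s\prod_j Q_{ij},
\]
where the $Q_{ij}$ are forms in $n$ variables of any fixed degrees between $1$ and $t$. There is a nonzero polynomial $P$ of degree at most $(ns)^C$ in the coefficients of the $Q_{ij}$ such that, whenever $P\neq0$, the algorithm recovers the formula with probability at least $0.9$. It receives $n,d,s,t$ and black-box access to $f$, and runs in time $\poly(n^t,s)$.
\end{theorem}

\textbf{Remarks.}
\begin{enumerate}
\item \emph{The range in Theorem \ref{thm:four}.} The lower bound for this model is $n^{\Omega(d/t)}$ \cite{KSS14,GKS20}. Raising it to $n^{\omega(d/t)}$ would separate $\mathsf{VP}$ from $\mathsf{VNP}$ \cite{Tav15}.
\item \emph{Other classes.} The sets $X_{u,i}$ are arbitrary, so Theorem \ref{thm:main} covers multilinear and set-multilinear shapes. The output has the same shape as the input. The theorem also covers regular formulas, whose fan-ins vary from layer to layer. If $w\ge d^{\epsilon}$ then $\sigma\le s^{1/\epsilon}$, and $\sigma$ is always quasi-polynomial in $s$ and $d$.
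\item \emph{Uniqueness.} The algorithm is not told the shape. Hence two non-degenerate formulas with the same parameters that compute the same polynomial agree up to reordering and scaling.
\item \emph{What is not covered.} The theorems do not apply to product gates of small fan-in, or when the degree is comparable to $n$. A power is a degenerate product, so they do not contain the result of \cite{GKS20}. We have not optimized the constants.
\end{enumerate}

\subsection{Techniques: learning from lower bounds}

\subsubsection{The measure and the ideals that contain it}

Choose a linear map $B:\F^n\to\F^N$ and put $V=\F^n$. We regard a node $g$ as the form $g\circ B$ on $V$. Let $Z_\mu\subseteq V$ be spanned by the first $\mu$ unit vectors. For a subspace $E\subseteq V$, let $S_e(E)$ be the space of degree-$e$ forms on $E$, and put
\[
H_\mu(e):=\dim S_e(Z_\mu)=\binom{e+\mu-1}{\mu-1}.
\]
Let $\cD_k$ be the span of the order-$k$ partial derivative operators on $V$. For a form $g$ of degree $D$, define
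\[
M_E(g):\cD_k\to S_{D-k}(E),\qquad \xi\mapsto(\xi g)|_E,
\]
and let $U_E(g)$ be its image. For generic $E$, the dimension of $U_E(g)$ is the \emph{affine projections of partials} measure of \cite{GKS20}.

For each product gate $T$ of degree $D$, fix a partition of its children into $w$ nonempty groups of degree at most $2D/w$. To obtain one, start with $w$ singletons and add each remaining child to a lightest group. Write $T=G_1\cdots G_w$ for the resulting factorization, and put
\[
d_j=\deg G_j,\qquad G_J=\prod_{j\in J}G_j,\qquad d_J=\deg G_J.
\]
Let $I_j(T)$ be the ideal of polynomials on $E$ generated by the forms $(T/G_J)|_E$ with $|J|\le j$. Its degree-$e$ part is $I_j(T)_e$. By the product rule, $U_E(T)\subseteq I_k(T)$, and a derivative along $E$ maps $I_j(T)$ into $I_{j+1}(T)$. The groups are used only in the analysis.

\subsubsection{From a sum to its terms}

Let $g=T_1+\cdots+T_{s'}$ be a sum gate. The scheme of \cite{GKS20} needs the equality $U_E(g)=\bigoplus_iU_E(T_i)$. Earlier works verify such equalities on an explicit instance where each summand can be written down. We do not know the spaces $U_E(T_i)$ for a deep formula, so we argue differently.

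It suffices that the row spaces of the matrices $M_E(T_i)$ be independent and that their column spaces be independent. For the rows, we change coordinates in each term separately and use the irreducibility of symmetric powers. For the columns, we prove that no nonzero element of $I_{2k}(T)_D$ has a zero of high order at a general point. This lets us degenerate the column spaces to multiples of high powers of linear forms, which are easy to separate.

To split the direct sum, we integrate it. The space
\[
L_E(g):=\{h\in S_D(E):\text{ every order-$k$ partial derivative of $h$ lies in }U_E(g)\}
\]
turns out to be exactly the span of the $T_i|_E$. By enlarging $E$ one direction at a time, we obtain $M_E(g')$ for a second combination $g'=\sum_ic_iT_i$. An eigenspace computation then isolates the terms. Finally, Hensel lifting provides black boxes for their factors, at a cost that stays polynomial through all levels of the recursion.

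\subsubsection{Non-degeneracy conditions}

\begin{definition}\label{def:good}
A sum gate $g=T_1+\cdots+T_{s'}$ of degree $D$ is \emph{good on $E$} if:
\begin{enumerate}
\item the sum $\sum_iI_{2k}(T_i)_D$ is direct;
\item $U_E(g)=\bigoplus_iU_E(T_i)$;
\item $L_E(g)=\langle T_1|_E,\ldots,T_{s'}|_E\rangle$;
\item the children of each $T_i$ restrict to absolutely irreducible, pairwise non-proportional forms on $E$.
\end{enumerate}
\end{definition}

Multiplying by a power of a linear form shows that Condition 1 gives directness in all degrees below $D$ as well. Conditions 1 and 4 imply that the $T_i|_E$ are linearly independent.

Let $\K\supseteq\F$ be algebraically closed of infinite transcendence degree. A property holds \emph{for general leaves} if it holds on a dense open subset of the space of all assignments to the leaves of forms on $\K^n$ of the prescribed degrees.

\begin{definition}\label{def:adm}
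An even integer $k\ge2$ and a function $\nu(D)$ are \emph{admissible} for a shape if $4k<w$ and the following hold at every sum gate $T_1+\cdots+T_{s'}$ of degree $D$, for both $\mu=\nu(D)$ and $\mu=\nu(D)+1$.
\begin{enumerate}
\item[(a)] $\mu\ge k+3$ and $H_\mu(D)\le n^k$.
\item[(b)] For some $r\ge1$ with $s\,r^2(\mu k)^k<n^{k/2}$, we have $\rank M_{Z_\mu}(T_i)\le r$ for all $i$ and all leaves.
\item[(c)] Condition 1 holds on $Z_\mu$ for general leaves.
\end{enumerate}
\end{definition}

The inequality in (b) forces $\mu<n/2$. Let $\theta$ denote the vector of leaf coefficients.

\begin{lemma}[Random formulas are non-degenerate]\label{lem:generic}
Let $k,\nu$ be admissible. For each sum gate $g$ of degree $D$ there is a nonzero polynomial $P_g(\theta,B,y)$ of degree $n^{O(k)}$, where $y\in V$, with the following property. If $P_g(\theta,B,y)\ne0$, then $y\notin Z_{\nu(D)}$, and $g$ is good on both $Z_{\nu(D)}$ and $Z_{\nu(D)}+\langle y\rangle$.
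\end{lemma}

A formula is \emph{non-degenerate} if $P_g(\theta,\cdot,\cdot)$ is a nonzero polynomial for every sum gate $g$. For each $g$, expand $P_g$ in $(B,y)$ and pick one nonzero coefficient. The polynomial $P(\theta)$ in the theorems is the product of these coefficients.

\subsection{Related work}

\textbf{Large top fan-in.} Non-degenerate homogeneous depth three circuits are learned in \cite{KS19}, which needs only $n=\Omega(d^2)$. Sums of powers of low-degree forms are treated in \cite{GKS20,BHKX22}, and the scheme is extended to noisy inputs in \cite{CGKMS24}. Bhargava, Garg, Kayal and Saha \cite{BGKS22} learn sums of terms that each depend on few linear forms. Our terms may depend on all the variables. The work closest to Theorem \ref{thm:four} is a report of Baraskar \cite{Bar}. It treats factors of the form $\sum_ac_ax_a^t$, and it considers general factors when access to the span of the terms is supplied. To our knowledge, polynomial-time proper learning with polynomial top fan-in was open even for random sums of products of quadratics.

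\medskip\noindent\textbf{Large depth.} Random multilinear formulas \cite{GKL11} and random formulas \cite{GKQ14} of fan-in two can be reconstructed efficiently. Random branching programs of small width are treated in \cite{KNS19}. Our result complements these: the sum gates may have fan-in much larger than $n$.

\medskip\noindent\textbf{Worst-case algorithms.} Kaplan, Shpilka and Tal \cite{KST26} reconstruct sums of powers deterministically and properly when the exponent is polynomially larger than the number of summands. Their paper surveys other worst-case results.

\medskip\noindent\textbf{Borrowed ideas.} The measure and the direct sum approach come from \cite{KS19,GKS20}. The eigenspace step follows Jennrich's tensor decomposition algorithm, and lifting from a subspace is standard in polynomial factorization \cite{KT90}. Lemma \ref{lem:translates} is a variant of the stationarity argument of \AA dlandsvik and of Nenashev \cite{Nen17}, developed for irreducible representations by Blomenhofer and Casarotti \cite{BC23}. The $I_j(T)$ are ideals of star configurations \cite{GHMN17}, and they underlie depth four lower bounds \cite{GKKS14}. Lemma \ref{lem:fat} uses the classical duality between powers of linear forms and multiple points \cite{EI95}.

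\subsection{Roadmap of the paper}

Section \ref{sec:learn} gives the algorithm and proves Theorem \ref{thm:main}. Section \ref{sec:four} proves Theorem \ref{thm:four}, and Section \ref{sec:open} lists open problems. The five geometric lemmas used along the way are proved in Appendix \ref{app}.

\section{Learning formulas with wide product gates}\label{sec:learn}

We use two published results.
\begin{itemize}
\item Given a black box for a polynomial over a sufficiently large field of the kind we consider, black boxes for its irreducible factors can be built in randomized polynomial time, using univariate factorization \cite{KT90}.
\item For every degree $e\ge2$ and every number of variables at least two, there are integer polynomials of degree at most $12e^6$ in the coefficients of a polynomial $p$ of degree at most $e$ with this property: over any field, they all vanish exactly when $\deg p<e$ or $p$ is reducible over the algebraic closure \cite{Kal95}.
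\end{itemize}
We also use ordinary interpolation. A form of degree $e\le d$ in $\mu$ variables is determined by its values at the $H_\mu(e)$ nonnegative integer vectors with coordinate sum $e$.

\subsection{The algorithm}

Fix admissible $k,\nu$ and choose $B$ at random, once and for all. All random choices are made from a sufficiently large finite subset of $\F$. Call the following procedure on the root.

\begin{quote}
\textbf{Algorithm 1.} \emph{Input:} a black box on $\F^N$ for a sum gate $g$ of degree $D$. Put $Z=Z_{\nu(D)}$.
\begin{enumerate}
\item Compute $M_Z(g)$ and $L_Z(g)$. Choose a random $h\in L_Z(g)$.
\item Repeat for $\dim\cD_k$ random vectors $y\in V$: compute $L_{Z+\langle y\rangle}(g)$ and find its element $h_y$ that restricts to $h$ on $Z$. Let $M'$ be the linear map on $\cD_k$ with $M'(\partial_y^k)=(\partial_y^kh_y)|_Z$ for these $y$.
\item Find the operator $\varphi$ on $U_Z(g)$ with $M'=\varphi\circ M_Z(g)$. Use its eigenspaces to compute the forms $T_i|_Z$.
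\item Write each $T_i|_Z$ as a product of irreducible forms.
\item Lift these factors to black boxes on $\F^N$. Interpolate those of degree at most $\tau$, and recurse on the others.
\end{enumerate}
\end{quote}

\subsection{Analysis of the algorithm}

Say that a non-root sum gate is a \emph{jump} if its value of $\nu$ is larger than that of the nearest sum gate above it. Let $\Gamma$ be the maximum, over root-to-leaf paths, of the product of $H_{\nu(D)+1}(D)$ over the jumps on the path, where $D$ is the degree of the jump.

\begin{proposition}\label{prop:alg}
Let $k,\nu$ be admissible, let $\Phi$ be a non-degenerate formula with $|\Phi|$ nodes, and let $|\F|$ exceed a fixed polynomial in $n^k$ and $|\Phi|$. Algorithm 1 recovers $\Phi$ with probability at least $0.9$, in time $\poly(N^\tau,n^k,|\Phi|,\Gamma)$.
\end{proposition}

We prove this step by step. Admissibility gives $s,d\le n^k$, so all spaces used at a gate have dimension $n^{O(k)}$. By Lemma \ref{lem:generic}, the Schwartz--Zippel lemma and a union bound, we may assume that each gate is good on all the subspaces used for it. In the same way, we may assume that the operators $\partial_y^k$ in Step 2 form a basis of $\cD_k$.

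\subsubsection*{Steps 1--2: Obtaining a second combination of the terms}

A value of $\partial_y^kg$ is found by interpolating $g$ along a line. Hence $M_E(g)$ can be computed with $n^{O(k)}$ queries, and then $L_E(g)$ is found by solving a linear system.

By Condition 3, $h=\sum_ic_iT_i|_Z$ for some $c_i\in\F$. These are distinct with high probability. Put $g'=\sum_ic_iT_i$. The $T_i|_Z$ are independent, so Condition 3 on $Z+\langle y\rangle$ shows that $h_y$ is unique and equals $g'|_{Z+\langle y\rangle}$. Therefore $M'=M_Z(g')$.

\subsubsection*{Steps 3--4: Separating the terms}

By Condition 2, there is an operator on $U_Z(g)$ that acts as multiplication by $c_i$ on $U_Z(T_i)$. It satisfies the equation in Step 3, and that equation has only one solution because $M_Z(g)$ maps onto $U_Z(g)$. So the eigenspaces of $\varphi$ are the nonzero spaces $U_Z(T_i)$.

Composing $M_Z(g)$ with the projection onto an eigenspace gives $M_Z(T_i)$. This map supplies all order-$k$ derivatives of $T_i|_Z$, and Euler's identity gives $T_i|_Z$ itself.

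Let $g_{ij}$ be the children of $T_i$. By Condition 4, Step 4 finds the forms $g_{ij}|_Z$ up to constants whose product over $j$ is $1$. Absorbing these constants into the children changes neither $T_i$ nor the goodness of any gate. We may therefore assume that the $g_{ij}|_Z$ are known exactly.

\subsubsection*{Step 5: Lifting}

\begin{lemma}\label{lem:lift}
Suppose that $g$ is good on $Z$ and that the $g_{ij}|_Z$ are known. For any $\va\in\F^N$, the polynomials $g_{ij}(Bz+u\va)$ in $(z,u)\in Z\times\F$ can be computed from $g(Bz+u\va)$ in time $n^{O(k)}$.
\end{lemma}

\begin{proof}
Write $g_{ij}(Bz+u\va)=\sum_eu^eg_{ij}^{(e)}(z)$. We find the coefficients by induction on $e\ge1$. The coefficient of $u^e$ in $g(Bz+u\va)$ is
\[
\sum_{i,j}g_{ij}^{(e)}\cdot(T_i/g_{ij})|_Z
\]
plus an expression in coefficients already found. This gives a linear system for the forms $g_{ij}^{(e)}$, which have degree $\deg g_{ij}-e$.

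Let $(\delta_{ij})$ be the difference of two solutions. The form $\sum_j\delta_{ij}(T_i/g_{ij})|_Z$ lies in $I_1(T_i)$, so it vanishes for each $i$ by Condition 1. By Condition 4, $g_{ij}|_Z$ then divides $\delta_{ij}$. Since $\delta_{ij}$ has smaller degree, it is zero. Thus the solution is unique.
\end{proof}

Setting $z=0$ and $u=1$ evaluates each child at $\va$. This gives the black boxes in Step 5, and correctness follows by induction down the tree.

It remains to bound the cost of these nested black boxes. For a sum gate $g$ of degree $D$, let $c(g)$ be the cost of computing $g(Bz+u\va)$, with $z\in Z_{\nu(D)}$, for a given $\va$. At the root, interpolation gives $c(g)=\poly(N,n^k)$. Otherwise, let $g^+$ be the nearest sum gate above $g$.

If $g$ is not a jump, its subspace is contained in that of $g^+$. One application of Lemma \ref{lem:lift} then suffices, and
\[
c(g)\le c(g^+)+n^{O(k)}.
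\]
If $g$ is a jump, we interpolate from $H_{\nu(D)+1}(D)$ point evaluations, and
\[
c(g)\le H_{\nu(D)+1}(D)\,\bigl(c(g^+)+\poly(N,n^k)\bigr).
\]
Hence $c(g)\le\Gamma\cdot\poly(N,n^k)$ at every gate. Each sum gate needs $n^{O(k)}$ evaluations and each leaf needs at most $N^\tau$. This proves Proposition \ref{prop:alg}.

\subsection{A random formula is non-degenerate (proof of Lemma \ref{lem:generic})}

We work over $\K$, first with arbitrary forms on $V=\K^n$ at the leaves. Two operations are available.
\begin{itemize}
\item \emph{Specializing.} A node of degree $e$ can be made equal to any product of $e$ linear forms. This follows by induction, setting all but one child of each sum gate to zero. A sum gate can be made equal to the sum of any two such products.
\item \emph{Twisting.} Any subformula can be composed with any $A\in\GL(V)$, independently of disjoint subformulas. Every automorphism of a subspace extends to such an $A$.
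\end{itemize}

The following three lemmas are proved in the appendix.

\begin{lemma}[Translates]\label{lem:translates}
Let $E$ be a vector space over $\K$, let $e\le d$, and let $W,R\subseteq S_e(E)$ satisfy $\dim W\cdot\dim R<\dim S_e(E)$. Then $W\cap(R\circ A)=0$ for general $A\in\GL(E)$.
\end{lemma}

\begin{lemma}[Rows]\label{lem:rows}
Let $k\le d$ be positive and even, and let $R_1,\ldots,R_s\subseteq S_k(V)$ have dimension at most $r$, where $r\ge1$ and $s\,r^2(\mu k)^k<n^{k/2}$. There are $A_i\in\GL(V)$, each fixing $Z_\mu$ pointwise, such that $\sum_iR_i\circ A_i$ is direct.
\end{lemma}

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $T$ be a product gate of degree $D$, and let $4k<w$ and $\mu\ge k+3$. The following holds for general leaves. If all order-$k$ derivatives of $h\in S_D(Z_\mu)$ lie in $I_k(T)$, then $h$ is a scalar multiple of $T|_{Z_\mu}$.
\end{lemma}

\subsubsection*{The four conditions hold for general leaves}

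Let $Z=Z_\mu$ with $\mu\in\{\nu(D),\nu(D)+1\}$. Condition 1 is part (c) of admissibility.

\emph{Condition 2.} The column spaces $U_Z(T_i)\subseteq I_k(T_i)$ are independent by Condition 1. The row space of $M_Z(T_i)$ can be identified with the span $R_i\subseteq S_k(V)$ of the forms
\[
y\mapsto(\partial_y^kT_i)(z),\qquad z\in Z.
\]
If $A$ fixes $Z$ pointwise, twisting $T_i$ by $A$ replaces $R_i$ by $R_i\circ A$. Start with leaves for which each $\dim R_i$ is maximal, and apply Lemma \ref{lem:rows}. The twisted row spaces are independent and still have maximal dimension. By semicontinuity of rank, the row spaces are independent for general leaves. Ranks add when both row spaces and column spaces are independent. So the inclusion $U_Z(g)\subseteq\bigoplus_iU_Z(T_i)$ is an equality.

\emph{Condition 3.} Condition 2 gives $T_i|_Z\in L_Z(g)$. Conversely, let $h\in L_Z(g)$. By Euler's identity, $h=\sum_ih_i$ with $h_i\in I_k(T_i)_D$. Let $\partial^\alpha$ be a derivative of order $k$ on $Z$. Then $\partial^\alpha h_i\in I_{2k}(T_i)$ for each $i$, while
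\[
\sum_i\partial^\alpha h_i\in U_Z(g)\subseteq\sum_iI_k(T_i).
\]
Condition 1 forces $\partial^\alpha h_i\in I_k(T_i)$. By Lemma \ref{lem:rigid}, $h_i$ is a scalar multiple of $T_i|_Z$.

\emph{Condition 4.} A child of degree $e\ge2$ specializes to the irreducible form $z_1^{e-1}z_2+z_3^e$, and a child of degree one specializes to $z_1$. Two different children specialize to powers of $z_1$ and of $z_2$. Irreducibility and non-proportionality are open conditions.

\subsubsection*{The polynomials $P_g$}

Now let $\theta$, $B$ and $y$ vary. For general $B$, the coordinates of $B$ indexed by any one set $X_{u,i}$ span $V^*$. As $\theta$ varies, the leaves composed with $B$ therefore range over all tuples of forms on $V$ of the prescribed degrees. A change of coordinates takes $Z_{\nu(D)}+\langle y\rangle$ to $Z_{\nu(D)+1}$ whenever $y\notin Z_{\nu(D)}$. Hence the four conditions hold on both subspaces for general $(\theta,B,y)$.

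Use coordinates $(z,u)\mapsto z+uy$ on the larger subspace. All matrices below have $n^{O(k)}$ rows, and their entries are polynomials of degree $O(d)$ in $(\theta,B,y)$. For each of the two subspaces $E$, we choose certificates as follows.
\begin{enumerate}
\item Take the matrix of the natural spanning set of $\sum_iI_{2k}(T_i)_D$. Its generic rank is the sum of the generic dimensions of the summands. Choose a nonzero minor of that order. Dimensions cannot increase under specialization, so Condition 1 holds wherever this minor is nonzero.
\item Choose a nonzero minor of $M_E(g)$ whose order is the sum of the generic ranks of the $M_E(T_i)$. It certifies Condition 2 for the same reason.
\item Consider the linear system $\partial^\alpha h=M_E(g)\xi_\alpha$ for $|\alpha|=k$, in the unknowns $h$ and $\xi_\alpha\in\cD_k$. Its solution space has dimension $\dim L_E(g)$ plus a fixed multiple of $\dim\ker M_E(g)$. Choose a nonzero minor of the largest possible order. Together with the minor in item 2, it certifies $\dim L_E(g)=s'$. Given the other three conditions, this is Condition 3.
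\item For each child of degree at least two, choose one of the polynomials of \cite{Kal95} that does not vanish generically. For each linear child, choose a generically nonzero coefficient. For each pair of siblings of equal degree, choose a generically nonzero $2\times2$ minor of their coefficient vectors.
\end{enumerate}
Let $P_g$ be the product of these certificates and the coordinate $y_{\nu(D)+1}$. It is nonzero and has degree $n^{O(k)}$. This proves Lemma \ref{lem:generic}.

\subsection{Setting of parameters (proof of Theorem \ref{thm:main})}

We must find admissible parameters. The main point is part (c). Lemma \ref{lem:translates} is too weak for it when the factors have large degree, so we use two further lemmas, also proved in the appendix. Let $e_1$ be the first unit vector.

\begin{lemma}[Order of vanishing]\label{lem:zero}
Let $T$ be a product gate of degree $D$, and let $1\le\kappa\le w^{1/8}/12$ and $\mu\ge12\kappa$. For general leaves, every nonzero element of $I_\kappa(T)_D\subseteq S_D(Z_\mu)$ has order of vanishing at most $D/w^{1/3}$ at $e_1$.
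\end{lemma}

\begin{lemma}[Separation]\label{lem:fat}
Let $D\le d$ and $b\le D/2$ satisfy $sH_\mu(b)\le H_\mu(D-b)$. Let $U_1,\ldots,U_s\subseteq S_D(Z_\mu)$ be subspaces whose nonzero elements have order of vanishing at most $b$ at $e_1$. There are $A_i\in\GL(Z_\mu)$ such that $\sum_iU_i\circ A_i$ is direct.
\end{lemma}

\textbf{The choice of $k$ and $\nu$.} Put $\lambda=\lceil\log s/\log w\rceil$, so that $s\le w^\lambda\le sw$ and $d^\lambda\le d\sigma$. Let $k$ be the least even integer with
\[
k\ge\max\{2,\ 100\lambda\log_nd\}.
\]
Then $k\le100\log_n\sigma+3$, so $n^k\le n^3\sigma^{100}$. For $C\ge2400^8$, the hypothesis on $w$ gives $2k\le w^{1/8}/12$. In particular $4k<w$ and $k^2\le w\le d$.

For a sum gate of degree $D\ge w$, put $b=\lfloor D/w^{1/3}\rfloor\ge1$. Then $w^{1/3}\le D/b\le2w^{1/3}$ and $D-2b\ge D/2$. Define
\[
\rho(\mu):=\frac{H_\mu(D-b)}{H_\mu(b)}=\prod_{i=1}^{\mu-1}\Bigl(1+\frac{D-2b}{b+i}\Bigr).
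\]
This is increasing and unbounded in $\mu$. Put $\nu_*=24k+4\lambda$, and let $\nu=\nu(D)$ be the least integer $\nu\ge\nu_*$ with $\rho(\nu)\ge s$.

\medskip\noindent\textbf{The size of $H_{\nu+1}(D)$.} We claim that
\begin{equation}\label{eq:jump}
\nu>\nu_*\quad\Longrightarrow\quad H_{\nu+1}(D)\le s^8w^5 .
\end{equation}
For $i\le b$, the $i$-th factor of $\rho$ is at least $D/(4b)\ge w^{1/4}$. So $b\ge4\lambda$ would give $\rho(\nu_*)\ge w^\lambda\ge s$. If $\nu>\nu_*$, we therefore have $b<4\lambda\le\nu-2$ and $\rho(\nu-1)<s$.

Now $H_{\nu-1}(D)=\prod_{i=1}^{\nu-2}(1+D/i)$. The first $b$ factors have product
\[
\binom{D+b}{b}\le\bigl(3(1+D/b)\bigr)^b\le w^{4\lambda}\le(sw)^4 .
\]
For $i>b$ we have
\[
1+\frac Di\le\Bigl(1+\frac D{4i}\Bigr)^4\le\Bigl(1+\frac{D-2b}{b+i}\Bigr)^4,
\]
so the remaining factors have product at most $\rho(\nu-1)^4<s^4$. Passing from $H_{\nu-1}(D)$ to $H_{\nu+1}(D)$ costs a factor of at most $(1+D/b)^2\le w$. This proves \eqref{eq:jump}.

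If $\nu=\nu_*$, then $H_{\nu+1}(D)\le d^{\nu_*}$. In both cases,
\[
H_{\nu+1}(D)\le H:=d^{24k+8\lambda}.
\]

\noindent\textbf{Admissibility.} Let $\mu\in\{\nu,\nu+1\}$, and take $r=H$, which bounds the dimension of the target of $M_{Z_\mu}(T)$. Since $(\mu/k)^k\le H_\mu(k)\le H$, we have $(\mu k)^k\le d^kH$. Therefore
\[
s\,r^2(\mu k)^k\le d^{\lambda+k}H^3=d^{73k+25\lambda}<n^{k/4}\cdot n^{k/4}.
\]
The last step uses $n\ge d^{300}$ and the choice of $k$. This gives (a) and (b).

For (c), choose leaves such that each $I_{2k}(T_i)_D$ has maximal dimension and satisfies the conclusion of Lemma \ref{lem:zero} with $\kappa=2k$. Since $\rho(\mu)\ge s$, Lemma \ref{lem:fat} gives twists that make these spaces independent. By semicontinuity, they are independent for general leaves.

\medskip\noindent\textbf{Running time.} Every jump has $\nu>\nu_*$, and a path contains at most $\log d/\log w$ sum gates. By \eqref{eq:jump},
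\[
\Gamma\le(s^8w^5)^{\log d/\log w}=\sigma^8d^5 .
\]
Also $|\Phi|\le2d\sigma$ and $n^k\le n^3\sigma^{100}$. Theorem \ref{thm:main} now follows from Lemma \ref{lem:generic} and Proposition \ref{prop:alg}. \qed

\section{Learning homogeneous $\Sigma\Pi\Sigma\Pi^{[t]}$ formulas}\label{sec:four}

We prove Theorem \ref{thm:four}. The shape has one sum gate, with $N=n$, $\tau=t$ and $w=\lfloor d/t\rfloor$. Every group $G_j$ has degree at most $2d/w\le3t$.

Let $k$ be the least even integer with $k\ge\max\{2,4\log_ns\}$. Then
\[
s\le n^{k/4},\qquad n^k\le n^2s^4,\qquad k\le \frac d{200t}+2\le\frac d{100t}.
\]
In particular $4k<w$. Put $\mu_0=\lfloor n^{1/(100t)}\rfloor\ge d^4$. For $\mu\le\mu_0$ and any term $T$,
\[
\rank M_{Z_\mu}(T)\le\dim I_{2k}(T)_d\le\binom w{2k}\mu^{6kt}\le r:=n^{0.07k}.
\]
Thus $sr^2\le n^{0.39k}$. Let $\nu$ be the least integer $\nu\ge k+3$ with $H_\nu(d)>n^{0.39k}$. Since $n^{1/(200t)}\ge d^2$,
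\[
H_{\mu_0-1}(d)\ge\Bigl(\frac{\mu_0-1}{d}\Bigr)^d\ge n^{d/(200t)}\ge n^{k/2},
\]
and so $\nu+1\le\mu_0$. We check admissibility for $\mu\in\{\nu,\nu+1\}$.
\begin{enumerate}
\item[(a)] If $\nu=k+3$, then $H_\mu(d)\le d^{k+3}\le n^k$. Otherwise, minimality gives $H_\mu(d)\le(d+1)^2n^{0.39k}\le n^k$.
\item[(b)] We have $s\,r^2(\mu k)^k\le n^{0.39k}(\mu_0d)^k<n^{k/2}$.
\item[(c)] Choose leaves for which each $I_{2k}(T_i)_d$ has maximal dimension. As $sr^2<H_\mu(d)$, Lemma \ref{lem:translates} lets us twist these spaces one at a time so that each meets the sum of the previous ones in zero. Semicontinuity gives (c).
\end{enumerate}
There are no jumps, so $\Gamma=1$, and $|\Phi|\le2sd$. Lemma \ref{lem:generic} and Proposition \ref{prop:alg} give the theorem. \qed

\section{Conclusion and open problems}\label{sec:open}

A lower bound for sums of products of $w$ factors, used without any knowledge of the factors, is enough to learn almost all formulas built from such products. The following questions remain.
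\begin{itemize}
\item \textbf{Unbalanced products.} Can one learn random formulas of constant depth in which one factor carries most of the degree? Lower bounds are known \cite{LST21}, but our ideals $I_{2k}(T_i)$ are then no longer independent.
\item \textbf{Small product fan-in.} Is there one algorithm that covers both Theorem \ref{thm:main} and the fan-in two formulas of \cite{GKQ14}?
\item \textbf{High degree.} Can the assumption $n\ge d^{300}$ be removed?
\item \textbf{Noise.} Are the matrices in Algorithm 1 well conditioned for random real leaves?
\end{itemize}

\appendix
\section{Proofs from Section \ref{sec:learn}}\label{app}

We work over $\K$ and write $Z=Z_\mu$. Outside the first two proofs, all forms are restricted to $Z$ and $S_e$ means $S_e(Z)$.

\subsection*{Proof of Lemma \ref{lem:translates}}

The conclusion is an open condition on $A$. Suppose that it fails for every $A$. Then $R_A:=R\cap(W\circ A)$ is nonzero for every $A$.

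Consider the subspaces of $R$ that contain $R_A$ for all $A$ in some dense open set. They are closed under intersection, so there is a smallest one, $R'$, and $R'\ne0$. By minimality, for each proper subspace $R''\subsetneq R'$, the set of $A$ with $R_A\not\subseteq R''$ is dense.

Put $m=\dim R$. Choosing $A_1,\ldots,A_m$ one after another, we see that the tuples with
\[
R'\subseteq\sum_{i=1}^mW\circ A_i
\]
form a dense set. This set is constructible, so it contains a dense open set $O$. Fix $(A_i)\in O$. For general $A$ we have $(A_iA)\in O$, and hence $R'\circ A^{-1}\subseteq\sum_iW\circ A_i$. This last condition is closed, so it holds for all $A$.

In characteristic zero or greater than $e$, the $\GL(E)$-module $S_e(E)$ is irreducible. Thus the translates of $R'$ span it, and $\dim S_e(E)\le m\dim W$. This is a contradiction. \qed

\subsection*{Proof of Lemma \ref{lem:rows}}

By induction, it suffices to treat two subspaces $W,R\subseteq S_k(V)$ with $\dim W\le(s-1)r$ and $\dim R\le r$. We must find $A$ fixing $Z$ pointwise with $W\cap(R\circ A)=0$.

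For a complement $Y$ of $Z$, use coordinates $(y,z)$ on $V=Y\oplus Z$. Let $P_Y\subseteq S_k(V)$ be spanned by the monomials of $z$-degree at least $k/2$. This is the degree-$k$ part of the $(k/2)$-th power of the ideal of $Y$, so $P_Y\circ A=P_{A^{-1}Y}$. The hypothesis gives
\[
\dim(W+R)\cdot\dim P_Y\le sr(\mu n)^{k/2}<(n/k)^k\le\dim S_k(V).
\]
By Lemma \ref{lem:translates}, we can choose the complement $Y$ so that $(W+R)\cap P_Y=0$. Then every nonzero element of $W$ or $R$ has a lowest component of some $z$-degree $j<k/2$.

For each $j<k/2$, take the elements of $W$ with no component of $z$-degree below $j$. Let $W_j\subseteq S_{k-j}(Y)$ be spanned by the coefficients of the degree-$j$ monomials in $z$ in these elements. Define $R'_j$ from $R$ in the same way. We have $\dim W_j\le\mu^j\dim W$ and $\dim R'_j\le\mu^j\dim R$. Since $\dim Y\ge n/2$,
\[
\dim W_j\cdot\dim R'_j\le sr^2\mu^k<(n/k)^{k/2}\le\dim S_{k-j}(Y).
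\]
By Lemma \ref{lem:translates}, a general $A\in\GL(Y)$ satisfies $W_j\cap(R'_j\circ A)=0$ for all $j<k/2$.

Extend $A$ by the identity on $Z$, so that it preserves $z$-degree. The lowest component of a nonzero element of $W\cap(R\circ A)$ would have a nonzero coefficient in some $W_j\cap(R'_j\circ A)$. Hence there is no such element. \qed

\subsection*{Proof of Lemma \ref{lem:rigid}}

For $J\subseteq[w]$, let $X_J\subseteq Z$ be the common zero set of the $G_j$ with $j\in J$. For general leaves and $1\le|J|\le k+2$, the part of $X_J$ where the differentials $dG_j$, $j\in J$, are dependent has codimension greater than $|J|$ in $Z$. Indeed, this is an open condition, by semicontinuity of dimension for homogeneous equations. It holds when the $G_j$ are products of linear forms in general position, because $\mu\ge k+3$. Consequently, every component of $X_J$ has codimension $|J|$, and the hypersurfaces meet transversally at its general point.

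We prove the following by downward induction on $j=k+1,\ldots,1$:
\begin{quote}
$(*)_j$\quad All derivatives of $h$ of order less than $j$ vanish on $X_J$ whenever $|J|=j$.
\end{quote}
If $|J|=k+1$, every generator of $I_k(T)$ vanishes on $X_J$. So the order-$k$ derivatives of $h$ vanish there, and Euler's identity gives $(*)_{k+1}$.

Assume $(*)_{j+1}$, where $1\le j\le k$. Let $p$ be a derivative of $h$ of order less than $j$, and let $|J|=j$. Suppose that $p$ does not vanish on a component $Y$ of $X_J$, viewed as a projective variety.

For $i\notin J$, transversality shows that $G_i$ cuts out on $Y$ a reduced divisor of degree $d_i\deg Y$, and that $Y$ is smooth at the general point of each component of this divisor. For different $i$ these divisors have no common component, since $X_{J\cup\{i,i'\}}$ has codimension $j+2$. By $(*)_{j+1}$, both $p$ and its first derivatives vanish on each of them. So $p|_Y$ vanishes to order at least two along each. B\'ezout's theorem gives
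\[
D\ge\deg p\ge2\sum_{i\notin J}d_i\ge2\,(D-2kD/w)>D,
\]
a contradiction. This proves $(*)_j$.

By $(*)_1$, the form $h$ vanishes on every hypersurface $G_i=0$. The $G_i$ are squarefree and pairwise coprime, so $T$ divides $h$. The two forms have the same degree. \qed

\subsection*{Proof of Lemma \ref{lem:zero}}

We first record a fact about differential operators. A form $\psi$ on $Z^*$ defines a constant-coefficient operator $\psi(\partial)$ on $Z$. Let $x_1,\ldots,x_\mu$ be coordinates on $Z$. If $\psi$ vanishes on $\langle x_1,\ldots,x_j\rangle\subseteq Z^*$, then $\psi(\partial)$ lies in the ideal $(\partial_{j+1},\ldots,\partial_\mu)$. Hence $\psi(\partial)^{m+1}$ kills every function $p/q$ in which $p$ is a polynomial of degree at most $m$ and $q$ is a polynomial in $x_1,\ldots,x_j$.

\medskip\noindent\textbf{Reduction to a special instance.} Choose linear forms $\ell_1,\ldots,\ell_w$ on $Z$ whose coefficients are algebraically independent over the prime field. The \emph{special instance} is $G_j=\ell_j^{d_j}$. For each $|J|\le\kappa$, fix a complement $C_J$ in $S_{d_J}$ to the degree-$d_J$ part of the ideal $(\ell_j^{d_j}:j\in J)$. In particular, $C_\emptyset=\K$.

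For general leaves, we still have $S_{d_J}=C_J+(G_j:j\in J)_{d_J}$, since surjectivity is an open condition. Downward induction on $|J|$ then gives
\[
I_\kappa(T)_D=\sum_{|J|\le\kappa}(T/G_J)\,C_J .
\]
Consider the linear map that takes $(p_J)\in\bigoplus_JC_J$ to the Taylor expansion of $\sum_Jp_J\,T/G_J$ at $e_1$, truncated at order $\lfloor D/w^{1/3}\rfloor$. It is enough to show that this map is injective. Injectivity is open, so we may work in the special instance. There $T(e_1)\ne0$, so it suffices to bound the order at $e_1$ of
\[
Q=\sum_{|J|\le\kappa}p_J/G_J,\qquad p_J\in C_J\text{ not all zero}.
\]

\noindent\textbf{Operators that detect one factor.} Put $E_J=\langle\ell_j:j\in J\rangle\subseteq Z^*$ and $q=\lceil w^{1/4}\rceil$. Fix $j\in[w]$. We seek a nonzero form $\psi_j$ of degree $q$, in the first $12\kappa$ coordinates of $Z^*$, that vanishes on every $E_J$ with $|J|=\kappa$ and $j\notin J$. The number of linear conditions is at most
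\[
\binom w\kappa\binom{q+\kappa-1}{\kappa-1}\le q^{4\kappa}(q+1)^{\kappa-1}\le q^{6\kappa-2}.
\]
Since $12\kappa\le\sqrt q$, the number of unknowns is
\[
\binom{q+12\kappa-1}{12\kappa-1}\ge\Bigl(\frac q{12\kappa}\Bigr)^{12\kappa-1}\ge q^{6\kappa-1/2}.
\]
So $\psi_j$ exists, with coefficients in the field generated by the coefficients of the $\ell_i$, $i\ne j$. Algebraic independence gives $\psi_j(\ell_j)\ne0$. Note that $\psi_j$ also vanishes on $E_J$ for smaller sets $J$ that omit $j$.

\medskip\noindent\textbf{Isolating one summand.} Choose a largest $J$ with $p_J\ne0$. If $J=\emptyset$, then $Q$ is a nonzero constant and we are done. Otherwise put $t=2D/w\ge2$ and $m=\lfloor\kappa t\rfloor$, so that every numerator in $Q$ has degree at most $m$. Let
\[
\psi=\prod_{j\in J}\psi_j^{m+1},\qquad \delta=\deg\psi\le2\kappa^2qt .
\]
Every other set $J'$ occurring in $Q$ omits some $j\in J$. By the fact above, $\psi(\partial)$ kills its summand. Therefore
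\begin{equation}\label{eq:isolate}
\psi(\partial)Q=\psi(\partial)(p_J/G_J)=\frac{p}{\prod_{j\in J}\ell_j^{d_j+\delta}},
\end{equation}
where $p$ is a form of degree $d_J+(|J|-1)\delta$. The assumption on $\kappa$ gives
\begin{equation}\label{eq:order}
d_J+|J|\delta\le3\kappa^3qt\le Dw^{-3/8}\le Dw^{-1/3}.
\end{equation}

We claim that $p\ne0$. Choose coordinates $(x',x'')$ on $Z$ with $x'=(\ell_j)_{j\in J}$. The \emph{polar part} of a Laurent polynomial is the sum of its terms in which every variable of $x'$ has negative exponent. Taking polar parts commutes with differentiation. The polar part of $p_J/G_J$ is nonzero, because $p_J\notin(\ell_j^{d_j}:j\in J)$. Let $Q_0$ be its component of highest degree in $x''$.

The component of that degree in the polar part of \eqref{eq:isolate} is $\psi_0(\partial')Q_0$, where $\psi_0=\psi|_{E_J}$. We have $\psi_0\ne0$, since each $\psi_j$ with $j\in J$ is nonzero on $E_J$. A monomial $\partial'^{\alpha}$ of order $\delta$ maps a monomial $x'^{-\beta}x''^{\gamma}$ of $Q_0$ to a multiple of $x'^{-\beta-\alpha}x''^{\gamma}$. The multiplier is nonzero: up to sign it is a product of positive integers, each at most $D$ by \eqref{eq:order}. The lexicographically largest $\alpha$ and $(\beta,\gamma)$ thus produce a term that cannot cancel. This proves the claim.

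A nonzero polynomial has order of vanishing at most its degree, and $\psi(\partial)$ lowers orders by at most $\delta$. So the order of $Q$ at $e_1$ is at most $\delta+\deg p=d_J+|J|\delta$. The lemma follows from \eqref{eq:order}. \qed

\subsection*{Proof of Lemma \ref{lem:fat}}

The order of a form at $e_1$ is the least degree in $z_2,\ldots,z_\mu$ of its monomials. Scale these variables by $\epsilon$ and let $\epsilon\to0$. In the Grassmannian, $U_i$ tends to the span of the lowest components of its elements, and this span lies in $z_1^{D-b}S_b$. Thus, for any nonzero linear form $\ell_i$, the orbit closure of $U_i$ contains a subspace of $\ell_i^{D-b}S_b$. Independence is an open condition on a product of Grassmannians. It therefore suffices to show that $\sum_i\ell_i^{D-b}S_b$ is direct when the $\ell_i$ have algebraically independent coefficients.

Fix $i$. Requiring a form of degree $D-b$ on $Z^*$ to have order greater than $b$ at a given nonzero point imposes $H_\mu(b)$ linear conditions. Since $(s-1)H_\mu(b)<H_\mu(D-b)$, some nonzero form $\psi$ of degree $D-b$ has order greater than $b$ at every $\ell_j$ with $j\ne i$. We may take its coefficients in the field generated by the coefficients of those $\ell_j$. Then $\psi(\ell_i)\ne0$.

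For $j\neq i$, choose coordinates with $x_1=\ell_j$. Then $\psi(\partial)\in(\partial_2,\ldots,\partial_\mu)^{b+1}$, so it kills $\ell_j^{D-b}S_b$.

Now choose coordinates with $x_1=\ell_i$, and take a nonzero element of $\ell_i^{D-b}S_b$. Let $x_1^{D-c}p(x_2,\ldots,x_\mu)$ be its component of highest degree $c\le b$ in $x_2,\ldots,x_\mu$. After applying $\psi(\partial)$, the component of that degree is
\[
\psi(\ell_i)\,\frac{(D-c)!}{(b-c)!}\,x_1^{b-c}\,p\ \ne\ 0 .
\]
So $\psi(\partial)$ is injective on the $i$-th summand and kills all the others. Since $i$ was arbitrary, the sum is direct. \qed

\end{document}
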